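\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\gp}{\mathfrak{p}}
\newcommand{\gM}{\mathfrak{M}}
\newcommand{\gN}{\mathfrak{N}}
\newcommand{\gL}{\mathfrak{L}}
\newcommand{\gP}{\mathfrak{P}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
\newcommand{\rbar}{\overline{r}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\theoremstyle{plain}
\newtheorem{ithm}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
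\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Crystalline lifts and geometric modularity]{On crystalline lifts and the weights of mod $p$ Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Diamond and Sasaki conjectured that crystalline lifts govern the weights in which a Galois representation arises from a mod $p$ Hilbert modular form. We prove the modularity direction of their conjecture for modular representations satisfying the Taylor--Wiles hypothesis. The totally real field, the ramification of the odd prime $p$ and the weight are all arbitrary, so every case of partial weight one is included. We also show that the opposite direction, as stated, fails for a small weight in the minimal cone.
\end{abstract}

\maketitle

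\section{Introduction}

\subsection{Background and motivation}
Edixhoven's form \cite{Ed} of the weight part of Serre's Conjecture determines every weight, including weight one, in which a modular representation of $G_\Q$ arises from a Katz modular form. Diamond and Sasaki proposed an analogue for a totally real field $F$, first for $p$ unramified in $F$ \cite{DS1} and then in general \cite[Conj.~6.3.2]{DS2}. Let $\rho:G_F\to\GL_2(\overline{\F}_p)$ be irreducible and modular, and let $\vec k$ lie in the positive minimal cone $\Xi_{\min}^+$. They predict that $\rho$ is \emph{geometrically modular} of weight $(\vec k,\vec m)$, meaning that it comes from a mod $p$ eigenform of that weight and of level prime to $p$, exactly when it has crystalline lifts of that weight at the primes over $p$.

Results in the direction from lifts to forms are usually proved under the Taylor--Wiles hypothesis:
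\begin{itemize}
\item[(TW)] $p$ is odd, $\rho|_{G_{F(\zeta_p)}}$ is irreducible, and if $p=5$ then the projective image of this restriction is not $A_5$.
\end{itemize}
For Serre weights the implication follows from the theorem of Gee, Liu and Savitt \cite{GLS2} together with \cite[Thm.~3]{DS2}. Cases of partial weight one with $p$ unramified were treated in \cite{DS1} and by Yang \cite{Ya} for quadratic fields, and by Wiersema \cite{Wi} in higher degree. For ramified $p$, the closest result is \cite[Thm.~4]{DS2}. There $F$ is quadratic, $\vec k=(1,w)$ with $2\le w\le p$, and the local representation must be reducible if $w=2$. For recent progress on the opposite implication, with $p$ unramified, see Kansal, Levin and Savitt \cite{KLS}.

These modularity arguments extract an irregular weight from a few Serre weights of $\rho$. As is observed in \cite[\S1.1]{DS2}, when $p$ is highly ramified, representations with the same Serre weights can have different predicted geometric weights. The general case therefore needs further information. We obtain it by deforming $\rho$ in characteristic $p$.

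\subsection{Outline of the paper}
Our main result is the following.

\begin{ithm}\label{main}
Let $F\ne\Q$ be a totally real field. Suppose that $\rho:G_F\to\GL_2(\overline{\F}_p)$ is geometrically modular of some weight and satisfies \textup{(TW)}. Let $\vec k\in\Z_{\ge1}^\Sigma$ and $\vec m\in\Z^\Sigma$. If $\rho|_{G_{F_\gp}}$ has a crystalline lift of weight $(\vec k_\gp,\vec m_\gp)$ for every $\gp|p$, then $\rho$ is geometrically modular of weight $(\vec k,\vec m)$.
\end{ithm}

The global hypotheses are those of \cite[Thm.~4]{DS2}. There is no condition on the degree of $F$, the ramification of $p$, the size of $\vec k$ or the shape of the local representations. The weight need not lie in the minimal cone, and the Breuil--M\'ezard Conjecture is not assumed.

The implication cannot be improved to the conjectured equivalence.

\begin{ithm}\label{counter}
For each $p\ge5$ there are a totally real field $F$, a representation $\rho$ satisfying \textup{(TW)}, and $\vec k\in\Xi_{\min}^+$ with all $k_\sigma\le p$, such that $\rho$ is geometrically modular of weight $(\vec k,-\vec1)$ but has no crystalline lift of that weight at any prime over $p$.
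\end{ithm}

We do not prove a corrected converse (see Remark~\ref{open}), nor do we remove (TW) or the assumption that $\rho$ is modular.

Section~2 treats $q$-expansions with coefficients in finite rings. Section~3 is local. We use the action of inertia on a tree of Breuil--Kisin lattices to pass from any crystalline lift to a lattice of small weight. We then deform this lattice over $\Lambda=E[[t]]$, for a finite field $E$, so that its Frobenius trace $\alpha$ becomes non-zero. Typically the deformed representation has two further lattices, each with fewer weight components equal to one, whose traces are $\alpha$ and $0$.

In Section~4 we show, by patching and induction on the number of such components, that every lattice gives a modular form. The forms attached to the two auxiliary lattices differ by $\alpha$ times the partial Frobenius of the desired form. We can divide by $\alpha$ in the family, even though it may vanish at $\rho$.

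Several ingredients come from elsewhere. Subtracting two eigenforms and inverting Frobenius is familiar from companion forms and doubling (see \cite{CG}), and is used at ordinary points in \cite[Thm.~7.4.6]{DS2}. Intermediate Breuil--Kisin lattices with a condition on the Galois action are used by Bartlett \cite{Ba}. For unramified $p$, irregular weights are related to tame types in \cite{BBH}. Producing Serre weights from potentially Barsotti--Tate lifts is Gee's method \cite{Ge}.

\subsection{Notation and conventions}
We keep the normalizations of \cite{DS2}, and $p$ is always odd. Let $S_p$ be the set of primes over $p$. The set $\Sigma$ of $p$-adic embeddings of $F$ consists of the $\sigma_{\gp,i,j}$ with $\gp\in S_p$, $i\in\Z/f_\gp\Z$ and $1\le j\le e_\gp$. We drop $\gp$ when it is fixed. The embedding $\sigma_{i,j}$ induces $\tau_i$ on the residue field, $\tau_{i+1}=\tau_i^p$, and $\omega_i$ is the associated fundamental character. With $\vec e_{i,j}$ the standard basis vectors, put
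\[
\vec e_{i,0}=p\,\vec e_{i-1,e},\qquad \vec h_{i,j}=\vec e_{i,j-1}-\vec e_{i,j}.
\]
The cone $\Xi^+_{\min}$ is defined by $0<k_{i,1}\le\dots\le k_{i,e}\le pk_{i+1,1}$.

Frobenius elements are geometric and correspond to uniformizers. We identify characters using class field theory. The cyclotomic character $\cyc$ has Hodge--Tate weight $1$, and a crystalline lift of weight $(\vec k,\vec m)$ has labelled weights $(-1-m_\sigma,-k_\sigma-m_\sigma)$. On an eigenform giving rise to $\rho$, the operators $T_v$ and $\Nm(v)S_v$ act by the trace and determinant of $\rho(\mathrm{Frob}_v)$. We write $\CO$ for the integers of a finite extension of $\Q_p$, with uniformizer $\varpi$ and residue field $E$, and enlarge it freely.

\section{Hilbert modular forms in characteristic $p$}

\subsection{$q$-expansions}\label{qexp}
Let $g$ be a cusp form over $E$ of weight $(\vec k,\vec m)$ and level prime to $p$. It has coefficients $r^x_\beta(g)$ for $x\in(\A_{F,\mathbf f}^{(p)})^\times$ and $\beta\in F_+^\times$ \cite[\S3.3]{DS2}. Fix a finite idele $\partial$ generating the different. There is a unique locally constant function $W_g$ on $\A_{F,\mathbf f}^\times$ with
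\[
W_g(\partial x\beta)=\|x\|^{-1}r^x_\beta(g).
\]
It determines $g$, vanishes unless $y_p$ is integral, and satisfies $W_g(ya)=\overline a^{\,-\vec m-\vec1}W_g(y)$ for $a\in\CO_{F,p}^\times$. At good primes,
\[
W_{T_vg}(y)=W_g(\varpi_vy)+\Nm(v)W_{S_vg}(y/\varpi_v).
\]
We use the following facts from \cite[\S\S3.5, 4.1, 4.2]{DS2}; those on $\Theta_i$ and $V_\gp$ are due to Diamond \cite{Di}. Effects on $W_g$ are given up to non-zero constants.
\begin{itemize}
\item Multiplication by the partial Hasse invariant $H_\sigma$ adds $\vec h_\sigma$ to $\vec k$. Multiplication by the invertible form $G_\sigma$ adds $\vec h_\sigma$ to $\vec m$. Neither changes $W_g$.
\item Twisting by a finite order idele class character multiplies $W_g$ by that character and leaves $\vec k$ unchanged.
\item The operator $\Theta_i$ adds $(\vec e_{i,e-1}+\vec e_{i,e},-\vec e_{i,e})$ to the weight and multiplies $W_g$ by $\theta_i(y)=\tau_i(y_\gp\bmod\gp)$. Moreover $H_{i,e}$ divides $\Theta_ig$ if and only if $H_{i,e}|g$ or $p|k_{i,e}$.
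\item The partial Frobenius $V_\gp$ replaces $W_g$ by $(VW_g)(y)=W_g(y/\pi)$, where $\pi$ is a uniformizer of $F_\gp$. On weights it acts by the linear map $V$ which sends $\vec e_{i,j}$ to $\vec e_{i,j-1}$ at $\gp$ and is the identity elsewhere. If $\Theta_ig=0$, then $g$ is the product of some $V_\gp(g_0)$ and a monomial in the $H_\sigma$ and $G_\sigma^{\pm1}$.
\end{itemize}
Apart from twisting, these operations are $\GL_2(\A_{F,\mathbf f}^{(p)})$-equivariant.

Fix an irreducible $\rho$ and put $\overline\psi=\cyc\det\rho$. Let $R$ be a finite $E$-algebra. We say that $W:\A_{F,\mathbf f}^\times\to R$ \emph{has weight} $(\vec k,\vec m)$ if it is an $R$-linear combination of functions $W_g$, where $g$ has that weight, any level prime to $p$, and $S_vg=\overline\psi(\varpi_v)g$ for almost all $v$. This can be tested after composing with an $E$-linear injection of $R$ into another such algebra.

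\subsection{Weight-shifting}
Consider the following moves on pairs $(\vec k,\vec m)$:
\begin{itemize}
\item[(G)] add $(0,\pm\vec h_\sigma)$;
\item[(H)] add $(\vec h_\sigma,0)$;
\item[($\Theta$)] add $(\vec e_{i,e-1}+\vec e_{i,e},-\vec e_{i,e})$;
\item[(B)] add $(2b\,\vec e_{i,e},-b\,\vec e_{i,e})$, where $1\le b\le p$ and $k_{i,e}+b\equiv1\bmod p$.
\end{itemize}
Write $(\vec k',\vec m')\preceq(\vec k,\vec m)$ if a sequence of moves leads from the first pair to the second.

\begin{lemma}\label{moves}
If $W$ has weight $(\vec k,\vec m)$, then $W$, $W$, $\theta_iW$ and $\theta_i^bW$ have the weights obtained by \textup{(G)}, \textup{(H)}, $(\Theta)$ and \textup{(B)} respectively.
\end{lemma}

\begin{proof}
Only (B) needs an argument, which is the classical one for $\Theta$-cycles. We may take $W=W_g$. Put $H=H_{i,e}$ and $\Theta=\Theta_i$; we must show that $H^b|\Theta^bg$. The forms $\Theta^pg$ and $\Theta_{i+1}g$ have proportional $q$-expansions, and their weights differ by
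\[
\Big(p\vec h_{i,e}-\vec h_{i+1,e}+2\sum\nolimits_j\vec h_{i+1,j},\ -\sum\nolimits_j\vec h_{i+1,j}\Big).
\]
Hence $H^p|\Theta^pg$. Suppose that $\Theta^bg=H^ag'$ with $a<b$ and $H\nmid g'$. The weights at $(i,e)$ of $g',\dots,\Theta^{p-b-1}g'$ are congruent to $a+1,\dots,a+p-b$, so are prime to $p$. Thus $H\nmid\Theta^{p-b}g'$. As $\Theta^pg=H^a\Theta^{p-b}g'$, this is a contradiction.
\end{proof}

\begin{lemma}\label{divide}
Fix $\gp$ and $\vec k\in\Z_{\ge1}^\Sigma$, and suppose that $W(y)=0$ unless $y_\gp$ is integral.
\begin{enumerate}
\item If $VW$ has weight $(V\vec k,\vec m)$, then $W$ has weight $(\vec k,\vec m)$.
\item Suppose that $W$ has weight $(\vec\kappa,\vec m)$ with $\vec\kappa-\vec k\in\sum_{i,j}\Z\vec h_{i,j}$, and that $(1-\alpha V)W$ has weight $(V\vec k,\vec m)$ for some $\alpha\in R$. Then $\alpha^cW$ has weight $(\vec k,\vec m)$, where $c$ depends only on $\vec\kappa$ and $\vec k$.
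\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may take $R=E$. Since $\theta_iVW=0$, the description of $\ker\Theta_i$ shows that $W$ has a weight $(\vec k_0,\vec m)$ such that $V(\vec k-\vec k_0)$ is a non-negative integral combination of the $\vec h_\sigma$. The map $V$ is the identity modulo the lattice with basis $\{\vec h_\sigma\}$, and it permutes the rays through these vectors. So $\vec k-\vec k_0$ is also such a combination.

(2) We have $V\vec k-\vec k=\sum_{i,j}k_{i,j}\vec h_{i,j}$, so $W$ has weight $(V^c\vec k,\vec m)$ for $c$ large. Suppose that $\alpha^aW$ has weight $(V^b\vec k,\vec m)$ with $b\ge1$. Then so does
\[
\alpha^{a+1}VW=\alpha^aW-\alpha^a(1-\alpha V)W.
\]
By (1), $\alpha^{a+1}W$ has weight $(V^{b-1}\vec k,\vec m)$. Repeat $c$ times.
\end{proof}

\subsection{Totally definite quaternionic forms}\label{quat}
Let $B$ be a totally definite quaternion algebra over $F$, split at $p$, and let $\vec k\in\Z_{\ge2}^\Sigma$. As in \cite[\S3.5]{DS2}, choose a character $\xi$ of $(\A_{F,\mathbf f}^{(p)})^\times$ with $\xi(\beta)=\beta^{\vec k/2-\vec1}\in E^\times$ on $\CO_{F,(p),+}^\times$. Let $U$ be a sufficiently small level prime to $p$ with $\xi(\det U^p)=1$. Let $S\supset S_p$ be a finite set containing the bad primes of $B$, $U$ and $\rho$. Write $\T$ for the $E$-algebra generated by the $T_\gp$, and by $T_v,S_v$ for $v\notin S$, on the localization of $M^B_{\vec k,-\vec1}(U,E)$ at $\rho$.

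\begin{lemma}\label{transfer}
Let $\vartheta:\T\to R$ be an $E$-algebra homomorphism with $\vartheta(S_v)=\overline\psi(\varpi_v)$. For $v\in S-S_p$ choose any $W_v\in C_c^\infty(F_v^\times,E)$. For other $v$, let $W_v$ be the $\CO_{F,v}^\times$-invariant function with
\[
\sum_{n\in\Z}W_v(\varpi_v^n)X^n=\big(1-\vartheta(T_v)X+\Nm(v)\overline\psi(\varpi_v)X^2\big)^{-1}.
\]
Then $\prod_vW_v$ has weight $(\vec k,-\vec1)$.
\end{lemma}

\begin{proof}
We add coefficients to the proof of \cite[Thm.~6.6.9]{DS2}. Twisting by $\xi$ identifies $M^B_{\vec k,-\vec1}(U,E)$ with the reduction of $M^B_{\vec k}(U,\CO)$, and rescales the Hecke operators just as it does for Hilbert modular forms \cite[\S\S3.5, 3.6]{DS2}. So $\T$ is a quotient of the corresponding localized Hecke algebra $\widetilde\T$ in characteristic zero, formed with the normalized operators at $p$. This algebra is reduced, finite and flat over $\CO$.

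As $\rho$ is irreducible, the Jacquet--Langlands correspondence attaches to each $\lambda:\widetilde\T\to\overline\Q_p$ a cuspidal representation of $\GL_2(\A_F)$ of weight $\vec k$. Kirillov models contain $C_c^\infty(F_v^\times)$. Hence this representation contains a form which is spherical outside $S-S_p$, and whose Kirillov function at $v\in S-S_p$ is a fixed integral lift of $|\cdot|_v\xi_v^{-1}W_v$. By the Hecke recursions of \cite[\S3.4]{DS2}, its normalized coefficients are $\lambda(T^x_\beta)$ for elements $T^x_\beta\in\widetilde\T$ independent of $\lambda$.

Every $\CO$-linear map $l:\widetilde\T\to\CO$ is a linear combination of the $\lambda$. By the $q$-expansion Principle, the $l(T^x_\beta)$ are therefore the coefficients of a cusp form over $\CO$. Take $l$ to lift the composite of $\vartheta$ with any linear form on $R$, reduce modulo $\varpi$, and twist by $\xi$.
\end{proof}

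\section{$p$-adic Hodge theory}

Fix $L=F_\gp$, with residue field $\F_q$ and uniformizer $\pi$, and a representation $\rbar:G_L\to\GL_2(E)$. Let $C^\flat$ be the tilt of the completion of $\overline L$. Let $u\in C^\flat$ be a system of $p$-power roots of $\pi$, with stabilizer $G_\infty\subset G_L$, and normalize the valuation by $v(u)=1$. Put $\Lambda=E[[t]]$ and $\CK=E((t))$.

\subsection{Lattices and their types}
We use the covariant \'etale $\varphi$-module
\[
M(r)=(r\otimes_{\F_p}\F_q((u))^{\mathrm{sep}})^{G_\infty}=\prod\nolimits_iM_i.
\]
Here $\F_q$ acts on $M_i$ through $\tau_i$, and $\varphi$ maps $M_{i+1}$ to $M_i$. For $A\in\Z^{\Z/f\Z}$, let $\chi_A$ be the tame character whose module is given by $\varphi(x_{i+1})=u^{A_i}x_i$. On inertia it is $\prod\omega_i^{-A_i}$.

A \emph{lattice} over $\Lambda$ is a collection $\gM$ of free $\Lambda[[u]]$-modules $\gM_i$ of rank two with isomorphisms $\varphi^*\gM_{i+1}[1/u]\cong\gM_i[1/u]$. It is a lattice \emph{for} $r:G_L\to\GL_2(\Lambda)$ if $\gM[1/u]/t^a\cong M(r/t^a)$ compatibly in $a$. Lattices over $E$ and $\CK$ are defined similarly.

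\begin{definition}
A \emph{type} is a collection of integers $\nu=(A_i,n_i,s_i)_i$ with $0\le n_i\le e$ and $s_i\ge1$, such that $s_i=1$ if $n_i=0$. Its weight $\wt(\nu)=(\vec k,\vec m)$ is
\[
\vec k=\vec1+\sum_i\Big(\sum_{j>e-n_i}\vec e_{i,j}+(s_i-1)\vec e_{i,e}\Big),\qquad
\vec m=-\vec1+\sum_iA_i\vec e_{i,e}.
\]
It is \emph{restricted} if all $s_i\le p$, \emph{regular} if all $n_i=e$, and \emph{Steinberg} if all $(n_i,s_i)=(e,p)$. A lattice $\gM$ \emph{has} the restricted type $\nu$ if for each $i$:
\begin{itemize}
\item $\varphi_A=u^{-A_i}\varphi$ maps $\gM_{i+1}$ to $\gM_i$, with determinant a unit times $u^{n_i+s_i-1}$;
\item if $n_i>0$, then some basis vector $y_{i+1}$ of $\gM_{i+1}$ has $\varphi_A(y_{i+1})\in u^{s_i}\gM_i$.
\end{itemize}
\end{definition}

The weights of restricted types are the quado-Barsotti--Tate weights of \cite[\S7.2]{DS2}. Since $s_i\le p$, the last condition depends only on $y_{i+1}\bmod u$. It is automatic if $s_i=1$. Twisting by $\chi_A^{-1}$ reduces local questions to the case $A=0$.

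Let $\Phi$ be the endomorphism $\varphi_A^f$ of $\gM_0/u$, and put $\alpha(\gM)=\tr\Phi$. Define a function on $L^\times$, supported on $\CO_L$, by
\[
W_\gM(y)=\chi_A(y)\tr\Sym^{\operatorname{ord}(y)}\Phi.
\]

Suppose that some $n_i$ is positive. Where $n_i=0$, choose $y_{i+1}$ recursively so that $\varphi_A(y_{i+1})\equiv y_i\bmod u$. In any bases $(x_i,y_i)$, which we call \emph{adapted}, $\varphi_A$ has matrices
\begin{equation}\label{C}
C_i=\begin{pmatrix}a_i&u^{s_i}b_i\\c_i&u^{s_i-1}d_i\end{pmatrix},\qquad a_id_i-ub_ic_i=u^{n_i}\cdot\text{unit},
\end{equation}
with $u|d_i$ if $n_i>0$. In particular $\det\Phi=0$ and $\alpha(\gM)=\prod a_i(0)$.

If $\gM$ is defined over $\Lambda$, then any lattice over $\CK$ inside $\gM\otimes\CK((u))$ descends to $\Lambda$. Indeed its intersection with $\gM[1/u]$ is reflexive over $\Lambda[[u]]$, hence free. This preserves types and the characteristic polynomial of $\Phi$.

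\subsection{Reductions of crystalline representations}
Choose $\gamma$ in the wild inertia group, fixing all $p$-power roots of unity, such that $\gamma(u)=\zeta u$ for a system $\zeta\in C^\flat$ of primitive ones. This is possible by \cite[Lemma~5.1.2]{Li}, applied over the maximal unramified extension. Then $\gamma$ and $G_\infty$ topologically generate $G_L$. Put
\[
\mu=\zeta-1,\qquad\nabla=(\gamma-1)/\mu,
\]
so that $v(\mu)=pe/(p-1)$ and $\nabla u^n\equiv nu^n\bmod\mu u^n$.

The operator $\nabla$ acts on $M(\rbar)\otimes C^\flat=\rbar\otimes_{\F_p}C^\flat$. Let $X$ be its matrix on a basis $(x,y)$ of an $E[[u]]$-lattice $\gL\subset M_i$. The entries lie in a finite product of copies of $C^\flat$, and $v(X)$ denotes the least valuation that occurs. We call $\max(0,-v(X))$ the \emph{defect} of $\gL$, and say that $\gL$ is \emph{logarithmic} if its defect is zero. In that case the reduction of $X$ is its \emph{residue}. The defect, and the discriminant of the residue, depend only on the vertex defined by $\gL$ in the Bruhat--Tits tree of $M_i$.

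\begin{lemma}\label{tree}
Suppose that $M_i$ contains a logarithmic lattice.
\begin{enumerate}
\item The logarithmic vertices form a subtree, and the defect of any vertex is its distance from this subtree.
\item A logarithmic vertex at distance $j$ from a lattice with residue zero has residue of discriminant $j^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every path starting at $\gL$ consists of lattices $\langle x,u^{-j}y\rangle$ for some basis $(x,y)$. On these, $\nabla$ has matrix
\begin{equation}\label{X}
\begin{pmatrix}X_{11}&\zeta^{-j}u^{-j}X_{12}\\u^jX_{21}&\zeta^{-j}X_{22}+(\zeta^{-j}-1)/\mu\end{pmatrix}.
\end{equation}
Both parts follow, provided that $v(X)$ is an integer for every lattice with $-1\le v(X)<0$. We show that it lies in both $\Z[1/p]$ and $\Z_{(p)}$.

Let $Y(g)$ be the matrix of $g\in G_L$. This is a cocycle, trivial on $G_\infty$, with $Y(\gamma)=1+\mu X$ and $v(\mu X)>0$. If $h\in G_\infty\cap I_L$, then $h\gamma\in\gamma^{\cyc(h)}G_\infty$. Hence $h(\mu X)\equiv\cyc(h)\mu X$ modulo terms of higher valuation. So the leading term of $X$ is fixed by tame inertia, and $v(X)\in\Z[1/p]$.

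Next let $\mathcal F$ be the maximal tame extension of $\F_q((u))$. Let $\mathcal E$ be the closure of $\overline\F_p+(\gamma-1)\mathcal F$ in $C^\flat$. For $0\ne a\in\Z_{(p)}$ we have
\[
v((\gamma-1)u^a)=a+p^{v_p(a)}v(\mu).
\]
This number has the same $p$-adic valuation as $a$, so it is non-zero and determines $a$. No cancellation can therefore occur, and non-zero elements of $\mathcal E$ have valuation in $\Z_{(p)}$.

Over a finite tame extension of $L$, we have $\rbar=\smat1c01$ in some basis $(v_1,v_2)$. Measured on the scale $v(\pi)=v(u)=1$, the ramification breaks of an abelian extension of exponent $p$ are at most $pe/(p-1)$. The Herbrand function of the Kummer tower is the identity up to that value. So the same bound holds over the field of norms \cite[\S3.3]{Win}, where it is strict because Artin--Schreier breaks are prime to $p$. The coordinates of $c$ over $\F_p$ are thus cut out over $\mathcal F$ by equations $w^p-w=z$ with $v(z)>-v(\mu)$. For such $w$,
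\[
(\gamma-1)w\in\F_p-\sum_{n\ge0}(\gamma-1)z^{p^n}\subset\mathcal E.
\]
Each factor of $\gL\otimes\CO_{\mathcal F}$ has a basis $u^av_1$, $u^b(v_2-w'v_1)$, where $a,b\in\Z_{(p)}$ and $w'$ is an element of $\mathcal F$ plus an $\overline\F_p$-linear combination of these $w$. In this basis $\nabla$ is triangular with integral diagonal. Its remaining entry is a unit times $u^{b-a}\mu^{-1}(c(\gamma)-(\gamma-1)w')$. Hence $v(X)\in\Z_{(p)}$.
\end{proof}

Call a lattice $\gM$ for $\rbar$ \emph{crystalline} if every $\gM_i$ has defect at most $e-1$.

\begin{proposition}\label{reduce}
If $\rbar$ has a crystalline lift of weight $(\vec k,\vec m)$ with all $k_\sigma\ge1$, then it has a crystalline lattice of a restricted type $\nu$ with $\wt(\nu)\preceq(\vec k,\vec m)$.
\end{proposition}

\begin{proof}
We first attach a type, not necessarily restricted, to each crystalline lattice $\gM$. We have $\nabla\varphi=\mu^{p-1}\varphi\nabla$. So if $X$ is the matrix of $\nabla$ on $\gM_{i+1}$, then its matrix on $\varphi^*\gM_{i+1}$ is
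\begin{equation}\label{Xprime}
X'=\mu^{p-1}\varphi(X),\qquad v(X')\ge p.
\end{equation}
Thus $\varphi^*\gM_{i+1}$ has residue zero, and all its neighbours are logarithmic. Let $\gP_i$ be the logarithmic vertex nearest to $\gM_i$, and let $A_i$ be maximal with $\varphi(\gM_{i+1})\subset u^{A_i}\gM_i$. If $\gM_i$ and $\varphi^*\gM_{i+1}$ are homothetic, put $(n_i,s_i)=(0,1)$. Otherwise let $n_i-1$ and $s_i$ be the distances from $\gP_i$ to $\gM_i$ and to $\varphi^*\gM_{i+1}$ respectively. Call the weight of this type $\wt(\gM)$. In either case, row $i$ of its first component, less $\vec1$, is
\begin{equation}\label{row}
(0,\dots,0,\underbrace{1,\dots,1}_{d},s),
\end{equation}
where $d$ and $s$ are these two distances.

\emph{Step 1: there is a crystalline lattice with $\wt(\gM)\preceq(\vec k,\vec m)$.}
Rearranging a row of $\vec k$ into increasing order is undone by moves (H), and $\vec m$ can be rearranged by (G). Relabelling the embeddings, we may assume that every row is increasing. Let $\widetilde\gM$ be the Breuil--Kisin module of the lift \cite{Ki1}, and let $\gM$ be its reduction.

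Fix $i$, and put $\pi_j=\sigma_{i,j}(\pi)$ and $r_j=k_{i,j}-1$. The free $\CO[[u]]$-modules $\widetilde\gM_i$ and $\varphi^*\widetilde\gM_{i+1}$ agree away from the points $u=\pi_j$. At $\pi_j$, the second has elementary divisors $m_{i,j}+1$ and $m_{i,j}+k_{i,j}$ in the first. For $I\subset\{1,\dots,e\}$ put $P_I=\prod_{j\in I}(u-\pi_j)$ and
\[
\widetilde\gL_I=\widetilde\gM_i[1/P_{I^c}]\cap\varphi^*\widetilde\gM_{i+1}[1/P_I].
\]
This module is reflexive, hence free.

Let $\mathbf A=A_{\inf}\otimes_{W(\F_q),\tau_i}\CO$, which is flat over $\CO[[u]]$ by \cite[Lemma~4.30]{BMS}. Here we write $\mu$ for $[\zeta]-1$, a unit multiple of $\varphi^{-1}(\mu)\prod_j(u-\pi_j)$. Since the lift is crystalline,
$(\gamma-1)\widetilde\gM\subset u\varphi^{-1}(\mu)A_{\inf}\widetilde\gM$
(\cite[Cor.~5.10]{GLS1}; see also \cite{Ba}). This gives
\begin{equation}\label{pole}
\nabla\widetilde\gL_I\subset uP_I^{-1}\mathbf A\widetilde\gL_I
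\end{equation}
for the full set $I$, and after applying $\varphi$, for the empty set. Now $\gamma(u-\pi_j)=(1+\eta_j)(u-\pi_j)$, where $\eta_j=u\mu/(u-\pi_j)$ lies in the radical of $\mathbf A$. So these two inclusions persist on inverting $P_{I^c}$ and $P_I$ respectively. Intersecting them, and using flatness, proves (\ref{pole}) for all $I$.

For $I=\{j:r_j>0\}$, the module $\widetilde\gL_I$ is a multiple of $\widetilde\gM_i$. Hence $\gM_i$ has defect $d\le\max(0,|I|-1)$. In particular $\gM$ is crystalline, and
\begin{equation}\label{positive}
r_j\ge1\quad\text{for }e-d\le j<e.
\end{equation}

For $I=\{e\}$, the reduction $\gL$ of $\widetilde\gL_I$ is logarithmic. To find its residue, consider the matrix of $u^{-1}(u-\pi_e)\nabla$ modulo $u-\pi_e$. Its characteristic polynomial can be computed after inverting $p$. We use a local basis $(u-\pi_e)^{-a}x$, $(u-\pi_e)^{-b}y$ with $x,y\in\widetilde\gL_\emptyset$ and $b-a=r_e$. The matrix is then triangular, with diagonal entries
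\[
\frac{(1+\eta_e)^{-a}-1}{\eta_e},\qquad\frac{(1+\eta_e)^{-b}-1}{\eta_e}.
\]
These are $-a$ and $-b$ modulo the radical, so the residue of $\gL$ has discriminant $r_e^2$.

Let $\ell$ be the distance from $\gL$ to $\varphi^*\gM_{i+1}$. Then $\ell\le r_e$ and $\ell\equiv r_e\bmod2$, so Lemma~\ref{tree}(2) gives $\ell\equiv\pm r_e\bmod2p$. Similarly the distance from $\gL$ to $\gM_i$ is at most $r'=\sum_{j<e}r_j$ and has the same parity. The path between them passes through $\gP_i$. Therefore
\[
|\ell-s|\le r'-d,\qquad\ell-s\equiv r'-d\bmod2.
\]
Starting from (\ref{row}), make $r'-d$ moves, each either $(\Theta)$ or addition of $\vec h_{i,e}$, so that the last entry becomes $\ell$. (There are none if $e=1$.) The other entries now have sum $r'$. By (\ref{positive}), moves (H) turn them into $r_1,\dots,r_{e-1}$. Finally, (B) reflects the last entry in the next multiple of $p$, so repeating it takes $\ell$ to $r_e$.

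These moves affect only row $i$ and preserve $\sum_j(k_{i,j}+2m_{i,j}+1)$. For both $\wt(\gM)$ and $(\vec k,\vec m)$, this sum is the valuation of $\det\varphi$. So we also arrive at $\vec m$, up to (G).

\emph{Step 2: passing to a restricted type.}
Let $\gM$ be crystalline, and suppose that $n_i>0$. For a suitable basis $(x,y)$ of $\gM_{i+1}$,
\[
\gP_i=\langle\varphi x,\ u^{-s_i}(\varphi y+z\varphi x)\rangle\quad\text{with }z\in uE[[u]].
\]
As $\gP_i$ is logarithmic, (\ref{Xprime}) gives
\begin{equation}\label{corner}
v(X'_{12}+\nabla z)\ge\min(s_i,\,p+v(z)).
\end{equation}
If $v(z)<p$ then $v(\nabla z)=v(z)$. It follows that $v(z)\ge\min(s_i,p)$. In particular, if all $s_i\le p$, then $\gM$ has the type that we attached to it.

Suppose that $s_i>p$. Then $v(z)\ge p$, so $v(\nabla z)>p$, and (\ref{corner}) gives $v(X_{12})>1-e$. Let $\gM'$ be obtained by replacing $\gM_{i+1}$ with $\langle x,u^{-1}y\rangle$. Its defect is less than $e$ by (\ref{X}), and is an integer by Lemma~\ref{tree}. So $\gM'$ is crystalline.

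We compare $(\vec\kappa,\vec\mu)=\wt(\gM)$ with $(\vec\kappa',\vec\mu')=\wt(\gM')$ in two stages, which also covers $f=1$. First, the vertex $\varphi^*\gM_{i+1}$ moves $p$ steps towards $\gP_i$. This lowers $s_i$ by $p$ and does not change $A_i$. Second, $\gM_{i+1}$ moves to a neighbour. This changes exactly one of the distances in (\ref{row}) by one, and raises $A_{i+1}$ by one precisely when that distance decreases. So for some $j\in[1,e]$, the difference $(\vec\kappa-\vec\kappa',\vec\mu-\vec\mu')$ is
\[
(\vec e_{i+1,0}-\vec e_{i+1,j},\,0)\quad\text{or}\quad(\vec e_{i+1,0}+\vec e_{i+1,j},\,-\vec e_{i+1,e}).
\]
The first is a sum of moves (H), and the second is $(\Theta)$ followed by moves (H). Thus $\wt(\gM')\preceq\wt(\gM)$. Since $\sum\kappa'_\sigma<\sum\kappa_\sigma$, the process terminates.
\end{proof}

\subsection{Potentially Barsotti--Tate lifts}
Put $L'=L(\pi^{1/(q-1)})$ and $u'=u^{1/(q-1)}$. Call a representation $r$ of $G_L$ \emph{potentially flat} if the duals of its finite quotients extend to finite flat group schemes over $\CO_{L'}$. Twisting by $\chi_A$ preserves this property.

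We use two facts about these group schemes. First, they are classified by torsion Breuil--Kisin modules of height at most one, and every such module is a quotient of a free one \cite[\S2.3]{Ki1}. Second, on their generic fibres, restriction to the Kummer tower is fully faithful \cite[Thm.~3.4.3]{Br}. As $G_L=G_{L'}G_\infty$, it follows that a $G_\infty$-isomorphism between potentially flat representations is $G_L$-equivariant.

For a restricted type, define $\delta_i\in\frac1{q-1}\Z$ by $p\delta_{i+1}=\delta_i+s_i-1$. Then $0\le\delta_i\le1$, and $\delta_i<1$ unless every $s_i=p$. On the bases $(x_i,u^{-\delta_i}y_i)$, the matrices (\ref{C}) become
\begin{equation}\label{N}
\begin{pmatrix}a_i&u^{1-\delta_i}b_i\\u^{\delta_i}c_i&d_i\end{pmatrix}.
\end{equation}

\begin{lemma}\label{flat}
Suppose that $\rbar$ has a crystalline lattice of restricted type $\nu$. Then one of the following holds:
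\begin{enumerate}
\item $\rbar$ is potentially flat, and has a lattice of a restricted non-Steinberg type $\nu'$ with $\wt(\nu')\preceq\wt(\nu)$;
\item $\nu$ is Steinberg, and $\rbar\cong\chi_A\lambda\otimes\smat1*0{\cyc^{-1}}$ with $\lambda$ unramified and $*$ tr\`es ramifi\'ee.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $A=0$. Let $\gN_i$ be the $E[[u']]$-span of $x_i$ and $u^{-\delta_i}y_i$, using any bases if all $n_i=0$. Its Frobenius matrices $C_i'$ are integral, with determinants of valuation $n_i\le e$. So $\gN$ has height at most one, and defines a second, finite flat, action of $G_{L'}$ on the space $T$ of $\rbar$. Let $\gamma'$ be the resulting action of $\gamma$. Put $D=\gamma\gamma'^{-1}-1\in\operatorname{End}(T)$, with matrices $D_i$ on $\gN_i$.

The matrix of $\gamma'-1$ has valuation greater than $e/(p-1)$, by the crystalline congruence used in Step~1 above, applied over $L'$. That of $\gamma-1$ has valuation at least $e/(p-1)+1-\delta_i$, by (\ref{X}). Hence $w_i=v(D_i)-e/(p-1)$ is non-negative, and is positive if $\delta_i<1$. On the other hand
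\begin{equation}\label{D}
D_i=C_i'\varphi(D_{i+1})C_i'^{-1},
\end{equation}
so $w_i\ge pw_{i+1}+e-n_i$. Therefore either $D=0$ and $\rbar$ is potentially flat, or all $w_i=0$ and $\nu$ is Steinberg. This proves (1) in the non-Steinberg case.

If $\nu$ is Steinberg, then $\gN$ descends to a lattice of type $(0,e,1)_i$, whose weight precedes $\wt(\nu)$ by (H). So we may assume that $\rbar$ is not potentially flat, and then all $w_i=0$. Iterating (\ref{D}) shows that $\varphi$ is not nilpotent on $\gN/u'$. Thus $\gN$ has an \'etale submodule of rank one. It gives a $G_\infty$-stable unramified line $T_1$, fixed by $\gamma'$. Since $\gN$ is $\varphi$-stable,
\[
T_1\subset\gN\otimes\CO_{C^\flat}\subset T\otimes\CO_{C^\flat}.
\]
As $v(D_i)>0$, we get $DT_1=0$. So $T_1$ is an unramified $G_L$-subrepresentation. By the determinant, $T/T_1$ is an unramified twist of $\cyc^{-1}$. The dual of such an extension is finite flat unless it is as in (2).
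\end{proof}

\begin{lemma}\label{lift}
Let $\gM$ be a lattice over $\Lambda$ of restricted, regular, non-Steinberg type, with $A=0$ and $\alpha(\gM)\ne0$. There is $\Delta_0\in\CO[[t]]$, non-zero modulo $\varpi$, with the following property. For any multiple $\Delta$ of $\Delta_0$ which is non-zero modulo $\varpi$, put $\CR=\CO[[t,z]]/(z\Delta-\varpi)$. Then there are $\widetilde r:G_L\to\GL_2(\CR)$ and $\widetilde\alpha\in\CR$ such that:
\begin{enumerate}
\item $\widetilde r\bmod z$ is potentially flat with lattice $\gM$, and $\widetilde\alpha\equiv\alpha(\gM)\bmod z$;
\item at each $\overline\Z_p$-point of $\CR$, the representation $\widetilde r$ is potentially crystalline with labelled weights $(0,-1)$ and inertial type $1\oplus[\prod\omega_i^{1-s_i}]$, and $\widetilde\alpha$ is the trace of $\varphi^f$ on $D_{\mathrm{crys}}(\widetilde r)$.
\end{enumerate}
\end{lemma}

Here $[\cdot]$ is the Teichm\"uller lift. Note that $\CR$ is regular and $\CO$-flat, with $\CR/z=\Lambda$.

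\begin{proof}
Lift $a_i,b_i,c_i,d_i$ to $\CO[[t,u]]$, and let $P_i=\prod_j(u-\sigma_{i,j}(\pi))$. Let $\Delta_0$ be the product over $i$ of the norms of $a_i$ from $\CO[[t,u]]/P_i$ to $\CO[[t]]$. It reduces to $\alpha(\gM)^e\ne0$.

In $\CR[[u]]$ we have $\varpi\in z\cdot(a_i,P_i)$. Also $a_id_i-ub_ic_i$ is a unit multiple of $P_i$ modulo $\varpi$. After changing $d_i$ by a multiple of $z$, it is therefore exactly a unit multiple of $P_i$. Now (\ref{N}) defines a Breuil--Kisin module $\widetilde\gN$ of height one over $L'$. It has the descent datum to $L$ which fixes the $x_i$ and $y_i$.

Its finite quotients give actions of $G_{L'}$ and of $G_\infty$ on $\CR^2$. By full faithfulness these combine to a representation $\widetilde r$, which satisfies (1). At a point of characteristic zero, the crystalline module over $L'$ is $(\widetilde\gN/u')[1/p]$, with its Frobenius and descent datum \cite{Ki1}. The labelled weights are read off from the determinants $P_i$. The group $\operatorname{Gal}(L'/L)$ acts on the two basis vectors by $1$ and $[\omega_i]^{-(q-1)\delta_i}=[\prod_j\omega_j^{1-s_j}]$.

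If some $s_i>1$, this character is non-trivial, and we take $\widetilde\alpha=\prod a_i(0)$. Otherwise we take $\widetilde\alpha=\prod a_i(0)+\prod d_i(0)$, whose second term vanishes modulo $z$.
\end{proof}

\subsection{Families of lattices}
A \emph{good pair} $(r,\gM)$ consists of a potentially flat lift $r:G_L\to\GL_2(\Lambda)$ of $\rbar$ with $\det r=\det\rbar$, and a lattice $\gM$ for $r$ of restricted non-Steinberg type. It is \emph{generic} if $\Phi$ has distinct eigenvalues in $\Lambda$. When some $n_i>0$, this just says that $\alpha(\gM)\ne0$.

\begin{lemma}\label{regular}
Let $\gM$ be a lattice over $\Lambda$ of restricted non-Steinberg type, with some $n_i>0$ and $\alpha(\gM)\ne0$. Then $\gM[1/u]$ contains a lattice $\gM''$ of restricted, regular, non-Steinberg type, with the same $A$ and with $W_{\gM''}=W_\gM$. The two weights $\vec k$ differ by an element of $\sum\Z\vec h_{i,j}$.
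\end{lemma}

\begin{proof}
We may work over $\CK$. Iterating $\alpha(\gM)^{-1}\varphi_A^f$ on a lift of the corresponding eigenvector of $\Phi$ converges $u$-adically. This gives adapted bases with $c_i=0$ and $a_i\in\CK^\times$. For integers $l_i\ge0$, put $\gM''_i=\langle x_i,u^{l_i}y_i\rangle$. Its determinants have valuations
\[
\ell_i=n_i+s_i-1+pl_{i+1}-l_i.
\]
Start with $l=0$, and increase $l_{i+1}$ by one whenever $\ell_i<e$. Each step increases $\sum\ell_i$ and keeps every $\ell_i\le e+p-1$, with at least one strict inequality. So the process ends, with $s_i''=\ell_i-e+1\in[1,p]$ not all equal to $p$. The second column of the new matrix is divisible by $u^{s_i''}$, since $s_i''\le\min(\ell_i,s_i+pl_{i+1})$. Hence $\gM''$ has type $(A_i,e,s_i'')_i$ and trace $\prod a_i$. The last assertion follows from the formula for $\ell_i$.
\end{proof}

\begin{lemma}\label{perturb}
Let $(r,\gM)$ be a good pair and $a\ge1$. After a finite extension of $\Lambda$, it is congruent modulo $t^a$ to a generic good pair of the same type.
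\end{lemma}

\begin{proof}
A singular matrix over $\Lambda$ kills a primitive vector. Applying this repeatedly, we can write the matrix of $\varphi_A$, when $n_i>0$, as
\[
G_1\smat100u\,G_2\cdots\smat100u\,G_{n_i}\smat100{u^{s_i}},\qquad G_j\in\GL_2(\Lambda[[u]]).
\]
When $n_i=0$ it is a single invertible matrix. Multiply each invertible factor by an element of $\operatorname{SL}_2(\Lambda)$ congruent to $1$ modulo $t^a$. This preserves the type and the determinant. The discriminant of $\Phi$ is a non-zero polynomial in these elements, as one sees by making all the factors diagonal modulo $u$. By Zariski density, we obtain a lattice $\gM^*$ for which it is non-zero. Extend $\Lambda$ to contain the eigenvalues.

The lattice $\gM^*$ belongs to a potentially flat $r^*$ with tame determinant. This follows from Lemmas~\ref{regular} and~\ref{lift}, unless all $n_i=0$, when $r^*$ is a twist of an unramified representation. The tame characters $\det r^*$ and $\det r$ agree on $G_\infty$, so they are equal. By full faithfulness, $r^*\equiv r\bmod t^a$ in a suitable basis.
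\end{proof}

The next lemma supplies the inductive step.

\begin{lemma}\label{companion}
Let $\gM$ have a restricted type $\nu$ which is not regular, with some $n_i>0$, and put $\wt(\nu)=(\vec k,\vec m)$. Then $\gM[1/u]$ contains a lattice $\gM'$ of a restricted non-Steinberg type $\nu'$ such that one of the following holds:
\begin{enumerate}
\item $\sum n_i'=\sum n_i$, $\sum s_i'<\sum s_i$, $W_{\gM'}=W_\gM$, and moves \textup{(H)} lead from $\wt(\nu')$ to $(\vec k,\vec m)$;
\item $\sum n'_i>\sum n_i$, and some sequence of moves leads from $\wt(\nu')$ to $(V\vec k,\vec m)$ and turns $W_{\gM'}$ into $\chi_A1_{\CO_L^\times}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that $A=0$, and use adapted bases.

Suppose first that $s_i=p$ and $n_{i+1}<e$ for some $i$. Replace $y_{i+1}$ by $u^{-1}y_{i+1}$. This removes the right factor $\smat100{u^p}$ from $C_i$ and multiplies $C_{i+1}$ on the left by $\smat100u$. The two matrices agree modulo $u$, so the characteristic polynomial of $\Phi$ is unchanged. If $f>1$, the new type has $(n_i',s_i')=(n_i-1,1)$ and $(n'_{i+1},s'_{i+1})=(n_{i+1}+1,s_{i+1})$, and
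\[
\vec k-\vec k'=(\vec e_{i,e-n_i+1}-\vec e_{i,e})+(\vec e_{i+1,0}-\vec e_{i+1,e-n_{i+1}}).
\]
If $f=1$, it has $(n_i',s_i')=(n_i,1)$, and $\vec k-\vec k'=\vec e_{i,0}-\vec e_{i,e}$. This gives (1).

Otherwise put $\varepsilon_i=1$ if $n_i<e$ and $\varepsilon_i=0$ if $n_i=e$. Thus $s_i<p$ whenever $\varepsilon_{i+1}=1$. Let $\gM'_i=\langle u^{\varepsilon_i}x_i,y_i\rangle$, with matrices
\[
\begin{pmatrix}u^{p\varepsilon_{i+1}-\varepsilon_i}a_i&u^{s_i-\varepsilon_i}b_i\\u^{p\varepsilon_{i+1}}c_i&u^{s_i-1}d_i\end{pmatrix}.
\]
The columns are divisible by $u^{p\varepsilon_{i+1}-\varepsilon_i}$ and $u^{s_i-\varepsilon_i}$. So $\gM'$ has the type given by $n_i'=n_i+\varepsilon_i$ and
\[
(A_i',s_i')=\begin{cases}(s_i-\varepsilon_i,\ p-s_i)&\text{if }\varepsilon_{i+1}=1,\\(-\varepsilon_i,\ s_i)&\text{if }\varepsilon_{i+1}=0.\end{cases}
\]
This is not Steinberg, since the first case occurs. From the definition of the weight of a type,
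\[
V\vec k-\vec k'=\sum_i(s_i-1)(\vec e_{i,e-1}+\vec e_{i,e})+\sum_{\varepsilon_{i+1}=0}2(p-s_i)\vec e_{i,e}.
\]
Apply (B) with $b=p-s_i$ at each $i$ with $\varepsilon_{i+1}=0$ and $s_i<p$. This is allowed because $k'_{i,e}=s_i+1$ there. Then apply $(\Theta)$ at each $i$, $s_i-1$ times. We reach $V\vec k$, and $A_i'$ becomes $(1-\varepsilon_i)-p(1-\varepsilon_{i+1})$, which moves (G) take to $0$.

If (B) or $(\Theta)$ was used, the resulting function is $1_{\CO_L^\times}$. If not, then all $s_i=\varepsilon_i=1$. The matrices are then $\smat0{b_i}0{d_i}$ modulo $u$, and some $d_i(0)=0$. So the new $\Phi$ is nilpotent, and already $W_{\gM'}=1_{\CO_L^\times}$.
\end{proof}

\begin{remark}
Take $e=2$, $f=1$ and $C_0=\smat tu10$, of weight $(1,2)$. At $t=0$ this is the locally irreducible case excluded in \cite[Thm.~4]{DS2}. Both $\gM''$ and $\gM'$ have weight $(2,p)$, and their traces are $t$ and $0$. The corresponding eigenforms coincide at $t=0$. The form of weight $(1,2)$ comes from their first order difference.
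\end{remark}

\section{Geometric modularity}

\subsection{Patching}
Let $\rho$ and $(\vec k,\vec m)$ be as in Theorem~\ref{main}. Apply Proposition~\ref{reduce} and Lemma~\ref{flat} at each $\gp$. Call $\gp$ \emph{exceptional} if case (2) of that lemma holds. At such a prime we fix the Steinberg type $\nu_\gp$, and let $W_\gp$ be $\chi_A\lambda$ on $\CO_L-\{0\}$ and zero elsewhere.

By the Grunwald--Wang theorem, choose a character $\eta$ of $G_F$ with $\eta^p=1$ which, among the primes over $p$, is ramified exactly at the exceptional ones. Put $\psi=[\overline\psi]\eta$. Choose a prime $w\nmid p$ whose Frobenius in the splitting field of $\rho\oplus\overline\chi_{\mathrm{cyc}}$ is a complex conjugation. Then $\rho$ has a special lift at $w$ with determinant $\psi\cyc^{-1}$. Let $B$ be the totally definite quaternion algebra unramified at all finite primes other than $w$.

Let $S$ be a finite set containing $S_p$, $w$, the primes ramified for $\rho$ or $\psi$, and a further prime at which to shrink the level. We also require that every character $\CO_{F,p}^\times\to E^\times$ extend to an idele class character unramified outside $S$. Finally, we require that the characters $\xi$ of \S\ref{quat} be unramified outside $S$ for the finitely many $\vec k$ coming from restricted types.

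For $v\in S$, let $R_v$ be the lifting ring of $\rho|_{G_{F_v}}$ with determinant $\psi\cyc^{-1}$. By (TW) and \cite[\S3.2]{Ki3}, there are sets $Q_N$ of Taylor--Wiles primes and surjections
\[
R_\infty=\Big(\widehat\bigotimes_{v\in S}R_v\Big)[[X_1,\dots,X_g]]\longrightarrow R_N\qquad(N\ge1).
\]
Here $R_N$ classifies deformations of $\rho$ with that determinant, unramified outside $S\cup Q_N$ and framed at $S$. The same data serve for twists of $\rho$ unramified outside $S$. We patch along a fixed non-principal ultrafilter, as in \cite[\S\S8, 9]{Sc}, and ``almost all $N$'' refers to it.

\begin{definition}
A \emph{point} of type $\nu=(\nu_\gp)$ is a local homomorphism $x:R_\infty\to\Lambda$, with local representations $r_v$, together with a good pair $(r_\gp,\gM_\gp)$ of type $\nu_\gp$ for each non-exceptional $\gp$. We require $r_v$ to be the constant lift at the other $v\in S$.

Let $R$ be a finite quotient of $\Lambda$. If $R_\infty\to R$ factors through $R_N$, it defines $\rho_{R,N}:G_F\to\GL_2(R)$. We then put $W_{R,N}=\prod_vW_v$, where $W_\gp=W_{\gM_\gp}$ for non-exceptional $\gp$, and for $v\nmid p$,
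\[
W_v(y)=\begin{cases}1_{\CO_{F,v}^\times}(y)&\text{if }v\in S\cup Q_N,\\
1_{\CO_{F,v}}(y)\tr\Sym^{\operatorname{ord}(y)}\rho_{R,N}(\mathrm{Frob}_v)&\text{otherwise.}\end{cases}
\]
The point is \emph{modular} if, for each $R$ and almost all $N$, the factorization exists and $W_{R,N}$ has weight $\wt(\nu)$.
\end{definition}

\begin{theorem}\label{points}
Every point is modular.
\end{theorem}

Modularity can be checked after a finite extension of $\Lambda$, and the condition for $R$ involves only the reduction of the point to $R$. The local representations $r_\gp$ can be varied independently of the other coordinates of $R_\infty$. So by Lemma~\ref{perturb}, for each $\nu$ it is enough to treat \emph{generic} points, namely those whose good pairs are all generic.

\subsection{Regular types}
We need the following result on prescribed lifts. It is proved in \cite[\S3.1]{Ge} under an ordinarity hypothesis which is removed by \cite{BLGG}; see also \cite[\S4]{GK}.

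\begin{theorem}[Gee; Barnet-Lamb--Gee--Geraghty]\label{prescribed}
Suppose that $\rho$ is modular and satisfies \textup{(TW)}. For $v|p$, let $R_v'$ be the potentially crystalline quotient of $R_v$ with labelled weights $(0,-1)$ and a fixed inertial type. For other $v\in S$, let $R_v'$ be the maximal reduced flat quotient. Choose an irreducible component of each $\operatorname{Spec}R'_v[1/p]$. Then $\rho$ has a modular lift of parallel weight two and determinant $\psi\cyc^{-1}$ which is unramified outside $S$ and lies on these components.
\end{theorem}

Our $\rho$ is modular in this sense by the proof of \cite[Thm.~5.2.1]{DS2}.

\begin{proposition}\label{base}
If every $\nu_\gp$ is regular, then every point of type $\nu$ is modular.
\end{proposition}

\begin{proof}
Let $x$ be generic. We twist by a global character so that all $A=0$. This changes the factors $W_v$ at $v\in S-S_p$ by characters, which Lemma~\ref{transfer} allows. Write $\wt(\nu)=(\vec\kappa,-\vec1)$. Put $\alpha_\gp=\alpha(\gM_\gp)$, or $\alpha_\gp=\lambda(\pi)$ if $\gp$ is exceptional. All these elements are non-zero.

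Define $R'_\gp$ using the inertial type $1\oplus\psi|_{I_\gp}$, and let $R'_\infty$ be the quotient of $R_\infty$ given by the $R_v'$. Enlarge $\CO$ so that all local components are geometrically irreducible, and so that each of the finitely many choices in Theorem~\ref{prescribed} is realized over $\CO$.

\emph{Local lifts.} Lemma~\ref{lift}, with one $\Delta$ for all $\gp$, lifts $(r_\gp,\alpha_\gp)$ to $(\widetilde r_\gp,\widetilde\alpha_\gp)$ over $\CR$ at the non-exceptional primes. An unramified twist which is trivial modulo $z$ makes the determinant $\psi\cyc^{-1}$.

At an exceptional prime, we use a lift over $\CO$ which is an extension of $\widetilde\lambda^{-1}\psi\cyc^{-1}$ by an unramified lift $\widetilde\lambda$ of $\lambda$, and we put $\widetilde\alpha_\gp=\widetilde\lambda(\pi)$. To construct it, we arrange that $\widetilde\lambda^2\psi^{-1}$ has leading terms $1+(\zeta_p-1)\beta$, with $\beta:G_L\to E$ a ramified homomorphism. By local duality, the residual classes which lift are those orthogonal to $\beta$. Varying $\widetilde\lambda$ changes $\beta$ by any unramified homomorphism, and a tr\`es ramifi\'ee class pairs non-trivially with these. So a suitable $\widetilde\lambda$ exists. The lift is potentially crystalline because $\psi$ is ramified.

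\emph{The patched module.} Choose a component of $R'_\gp$ containing the image of $\operatorname{Spec}\CR$ for each $\gp$, and a special component at $w$. Let $\rho_\Pi$ be given by Theorem~\ref{prescribed}. It is special at $w$, so $\Pi$ transfers to $B$.

Let $M_N$ be the space of $\CO$-valued forms on $B$ of weight two and central character $\psi$, localized as in the Taylor--Wiles method, with the following level. At $\gp$ it is $U_1$ of the conductor of $\psi_\gp$. At $S-S_p$ it is fixed, sufficiently small, and such that $\Pi$ contributes. At $Q_N$ it is the Taylor--Wiles level. Patching \cite[\S\S3.3, 3.4]{Ki3} gives a maximal Cohen--Macaulay $R'_\infty$-module $M_\infty$ with commuting operators $T_\gp$. Its support is a union of irreducible components.

The trace of $\varphi^f$ on $D_{\mathrm{crys}}$ is interpolated by an element of $R'_\gp[1/p]$ \cite[\S\S2.5, 2.7]{Ki2}. By local-global compatibility, $T_\gp$ acts as this element at each finite level, and hence on $M_\infty[1/p]$.

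Lift $x$ to $\widetilde x:R'_\infty\to\CR$, using $\widetilde r_\gp$ at $\gp$ and $\rho_\Pi$ at $S-S_p$. Then $\widetilde x$ and the point defined by $\Pi$ lie on a common component. The latter point is in the support of $M_\infty$. It is a regular point of $R'_\infty[1/p]$, by \cite[Thm.~3.3.8]{Ki2} and \cite[Lemma~1.3.2]{BLGGT}, so it lies on only one component. Thus $(\widetilde x,(\widetilde\alpha_\gp))$ is in the support of $M_\infty$ over $R_\infty[T_\gp:\gp|p]$. So is its specialization $(x,(\alpha_\gp))$.

\emph{Return to finite level.} It follows that the base change of $M_\infty$ along $(x,(\alpha_\gp))$ has $\Lambda$ as a quotient. Hence for each $a$ and almost all $N$, the map $x\bmod t^a$ factors through $R_N$, and there is a Hecke-equivariant map
\[
M_N/\varpi\longrightarrow\Lambda/t^a
\]
whose image contains a unit. On the target, $T_v$ acts by the trace of Frobenius and $T_\gp$ by $\alpha_\gp$.

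We now use Hida's change of weight. Modulo $\varpi$ the character $\psi_\gp$ is tame, so $T_\gp$ lowers the level from $U_0(\gp^c)$ to $U_0(\gp^{c-1})$ for $c\ge2$. The space $M^B_{\vec\kappa,-\vec1}(U,E)$ embeds Hecke-equivariantly in the weight two forms of character $\overline\psi$ with Iwahori level at those $\gp$ where $\vec\kappa_\gp\ne\vec2$. The cokernel is killed by $\prod T_\gp$; see the proofs of \cite[Thms.~5.3.1, 6.6.8]{DS2}. So a power $(\prod T_\gp)^c$, independent of $N$, maps $M_N/\varpi$ into $M^B_{\vec\kappa,-\vec1}(U,E)$.

Any Hecke polynomial which vanishes in $\T$ therefore has its value in $\Lambda/t^a$ killed by $(\prod\alpha_\gp)^c\ne0$. Given $R$, take $a$ large. The eigenvalues then define a homomorphism $\T\to R$, and Lemma~\ref{transfer} applies with $S\cup Q_N$ in place of $S$.
\end{proof}

\subsection{Partial weight one}

\begin{proof}[Proof of Theorem~\ref{points}]
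We use induction on $\sum_{\gp,i}(e_\gp-n_{\gp,i})$, the number of components of the weight equal to one, and then on $\sum_{\gp,i}s_{\gp,i}$. If the first sum is zero, Proposition~\ref{base} applies.

Otherwise choose $\gp$ with $\nu_\gp$ not regular, and let $x$ be a generic point of type $\nu$. Write $\gM=\gM_\gp$ and $\wt(\nu)=(\vec\kappa,\vec\mu)$. We will change $\gM$ but keep $x$ and the other lattices, so only the factor of $W=W_{R,N}$ at $\gp$ changes. Assertions about weights below hold for each $R$ and almost all $N$.

It is enough to find $0\ne\beta\in\Lambda$, independent of $R$ and $N$, such that $\beta W$ has weight $(\vec\kappa,\vec\mu)$. Indeed multiplication by $\beta$ embeds $\Lambda/t^a$ in $\Lambda/\beta t^a$.

Suppose first that all $n_i=0$ at $\gp$, and let $\alpha_1\ne\alpha_2$ be the eigenvalues of $\Phi$. Over $\CK$, the lattice is the direct sum of corresponding $\varphi_A$-stable lines $\gM^{(1)}$ and $\gM^{(2)}$. The lattices
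\[
\gM^{(1)}\oplus u\gM^{(2)}\quad\text{and}\quad u\gM^{(1)}\oplus\gM^{(2)}
\]
have type $(A_i,1,p-1)_i$ and traces $\alpha_1$ and $\alpha_2$. By induction, the resulting functions $W_1$ and $W_2$ are defined and have weight $(V\vec\kappa,\vec\mu)$. Moreover
\[
W_1-W_2=\chi_A(\pi)(\alpha_1-\alpha_2)VW.
\]
By Lemma~\ref{divide}(1), we can take $\beta=\alpha_1-\alpha_2$.

Suppose now that some $n_i>0$, so that $\alpha=\alpha(\gM)\ne0$. Apply Lemma~\ref{companion}. In case (1), the induction hypothesis for $\gM'$ and Lemma~\ref{moves} finish the proof. In case (2), they show that
\[
W\cdot1_{\CO_L^\times}=(1-\chi_A(\pi)\alpha V)W
\]
has weight $(V\vec\kappa,\vec\mu)$. The induction hypothesis also applies to the lattice $\gM''$ of Lemma~\ref{regular}. It shows that $W$ has a weight $(\vec\kappa'',\vec\mu)$ with $\vec\kappa''-\vec\kappa\in\sum\Z\vec h_{i,j}$. By Lemma~\ref{divide}(2), we can take $\beta$ to be a power of $\alpha$.
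\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take the constant homomorphism $R_\infty\to E\subset\Lambda$, with the lattices supplied by Proposition~\ref{reduce} and Lemma~\ref{flat}. This is a point of a type $\nu$ with $\wt(\nu)\preceq(\vec k,\vec m)$. By Theorem~\ref{points}, $W_{E,N}$ has weight $\wt(\nu)$ for some $N$. By Lemma~\ref{moves}, its product with a monomial in the $\theta_{\gp,i}$ is $W_g$ for a cusp form $g$ of weight $(\vec k,\vec m)$ and level prime to $p$. We have $W_g(1)=1$, so $g\ne0$. The formula for $T_v$ in \S\ref{qexp} shows that $g$ is an eigenform giving rise to $\rho$.
\end{proof}

\subsection{The converse}
We use the following dimension count, which is applied in \cite[\S1.1]{KLS} to a weight outside the minimal cone. By \cite[Thms.~4.8.12, 4.8.14]{EG}, the representations of $G_L$ with a crystalline lift of weight $(\vec k,\vec m)$ are the $\overline\F_p$-points of a closed substack of the Emerton--Gee stack. Its dimension is $\#\{\sigma:k_\sigma>1\}$.

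\begin{proof}[Proof of Theorem~\ref{counter}]
Let $L/\Q_p$ be totally ramified of degree three. Then $\vec h_1=(-1,0,p)$ and $\vec h_3=(0,1,-1)$. The weight
\[
(1,p,p)=(2,2,p-2)+\vec h_1+(p-2)\vec h_3
\]
lies in $\Xi_{\min}^+$. With $\vec m=-\vec1$, the substacks for $(2,2,p-2)$ and $(1,p,p)$ have dimensions three and two. So some $\rbar$ has a crystalline lift of the first weight but none of the second. The same is then true of its unramified twists.

By \cite[Appendix~A]{GK}, there are a totally real $F$ and a modular $\rho$ satisfying (TW) such that, for every $\gp|p$, we have $F_\gp\cong L$ and $\rho|_{G_{F_\gp}}$ is an unramified twist of $\rbar$. By \cite[Cor.~6.5.7]{DS2} and Theorem~\ref{main}, $\rho$ is geometrically modular of the weight which is $(2,2,p-2)$ at each $\gp$. Multiplying by partial Hasse invariants gives the weight which is $(1,p,p)$ at each $\gp$.
\end{proof}

\begin{remark}\label{open}
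This disproves \cite[Conj.~6.3.2]{DS2} as stated, but not the variant in \cite[Rmk.~6.3.3]{DS2}. That variant asks only for crystalline lifts of some weight $\vec k'\in\Xi^+_{\min}$ from which $\vec k$ is reached by moves (H). Under its global hypotheses, Theorem~\ref{main} shows that this condition is sufficient for geometric modularity. We have not proved that it is necessary.
\end{remark}

\end{document}
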